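\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{para}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ox}{\otimes}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[On affine Hopf algebras of finite GK dimension]{On affine Hopf algebras of finite Gelfand--Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak Hopf algebra with base $k^X$, regarded as a bimonoid in a duoidal category, is a linear category with a comultiplication. Gluing its objects along an action of a finite group on $X$ is shown to produce an ordinary Hopf algebra. Applied to the Lee--Yang weak Hopf algebra, this gives a finitely presented Hopf algebra of Gelfand--Kirillov dimension three which is neither left nor right noetherian. Thus the question whether all affine Hopf algebras of finite Gelfand--Kirillov dimension are noetherian has a negative answer. The example is prime and hereditary, and over the complex numbers it comes from a compact matrix quantum group. As a corollary, there are counterexamples over every field.
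\end{abstract}

\maketitle

\section*{Introduction.}

In the classical families of Hopf algebras, polynomial growth forces the ascending chain condition. For affine (that is, finitely generated) commutative Hopf algebras this is Hilbert's basis theorem. For group algebras of finitely generated groups it follows from the theorems of Gromov \cite{Gro} and Hall \cite{Hall}. Over an algebraically closed field of characteristic zero, it was proven by Zhuang \cite{Zhuang} for connected Hopf algebras, and by Goodearl and Zhang \cite{GZ} for affine Hopf domains of Gelfand--Kirillov (GK) dimension two with $\Ext^1(k,k)\neq 0$. The general question was posed by Brown and Gilmartin in \cite{BGi}; see also the surveys \cite{And,BZ}.
\begin{center}
\emph{Is every affine Hopf algebra of finite GK dimension noetherian?}
\end{center}
Neighbouring questions have seen recent progress. Sciandra \cite{Sci} proved that noetherian Hopf algebras have bijective antipodes. Huang, Tang, Wang and Zhang \cite{HTWZ} studied when noetherian Hopf algebras are affine, and they list a proof that affine PI Hopf algebras are noetherian as being in preparation. To our knowledge, the displayed question has remained open. The aim of this paper is to answer it in the negative.

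The counterexample is made from a \emph{weak} Hopf algebra. B\"ohm, G\'omez-Torrecillas and L\'opez-Centella \cite{BGL} described weak bialgebras as bimonoids in duoidal categories. In this description the multiplication and the comultiplication live on two different monoidal products, tied together only by an interchange law. A weak bialgebra then behaves like a category, and the maps which change its base are coalgebra maps that respect the multiplication only on composable pairs. We too treat a weak bialgebra as a category. Their description is recalled, for a base algebra $k^X$, in Section \ref{sec:prelims}.

In Section \ref{sec:gluing} we change the objects of such a bimonoid. Its underlying monoid is a linear category with object set $X\times X$. We glue these objects along an action of a finite group on $X$, and let the new composites be free. The gluing keeps apart any two objects which the interchange law has to distinguish. For this reason the comultiplication survives, and the result is an \emph{ordinary} Hopf algebra. The construction extends the universal group of a groupoid \cite{Hig}. It is close in spirit to the free wreath products in \cite{Bic,TW}.

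One expects exponential growth from a free construction. However, if the hom spaces of the category are sparse enough, then few new composites appear. This happens for the thirteen dimensional Lee--Yang weak Hopf algebra of B\"ohm and Szlach\'anyi \cite{BSz}, which is re-derived in Section \ref{sec:LY}. Gluing its four objects in two pairs, we obtain a Hopf algebra $H$. In Section \ref{sec:algebra} we find a basis of $H$ and an infinite set of orthogonal idempotents in it. In Section \ref{sec:growth} we decompose $H$ as a coalgebra and compute its growth exactly. This leads to our main result, Theorem \ref{thm:main}: \emph{over any field containing a root of $z^2+z=1$, the Hopf algebra $H$ is finitely presented, it has GK dimension three, and it is not noetherian on either side.} It is cosemisimple unless the characteristic is two. Galois descent gives counterexamples over all other fields. Finally, in Section \ref{sec:further} we show that $H$ has global dimension one but it is not Artin--Schelter Gorenstein, and that over $\mathbb C$ it defines a compact matrix quantum group.

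As an algebra, $H$ is well known. It is the Leavitt path algebra of the graph which Hong and Szyma\'nski \cite{HS} attached to the quantum $3$-sphere, and its GK dimension and heredity are covered by \cite{AAJZ} and \cite{AMP}. What is new is that this algebra carries a Hopf algebra structure. Our guiding picture was the free product of the Fibonacci category with a group of order two, familiar from subfactor theory \cite{BJ,IMP}. The proof of Theorem \ref{thm:main} uses none of these results.

\tableofcontents

\section{Preliminaries.}\label{sec:prelims}

We work over a field $k$. Comultiplications are written as $\Delta(w)=w_1\ox w_2$, with implicit summation.

\subsection{Growth}
Let an algebra $A$ be generated by a finite dimensional subspace $V$ containing $1$. Its \emph{GK dimension} is
\[
\GK A=\limsup_{n\to\infty}\frac{\log\dim V^n}{\log n}.
\]
It does not depend on $V$, and it does not change under extension of the base field.

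\subsection{Multiplicative matrices}
A square matrix $(x_{\alpha\beta})$ with entries in a coalgebra is \emph{multiplicative} if $\Delta(x_{\alpha\beta})=\sum_\gamma x_{\alpha\gamma}\ox x_{\gamma\beta}$ and $\epsilon(x_{\alpha\beta})=\delta_{\alpha\beta}$. If the $d^2$ entries of such a matrix are linearly independent, then they span a simple subcoalgebra, isomorphic to $M_d(k)^*$.

\subsection{Weak Hopf algebras as bimonoids}\label{sub:bimonoid}
Let $X$ be a finite set and $R=k^X$. A bimodule over $R\ox R^{op}\cong k^{X\times X}$ is a direct sum $M=\bigoplus M^{ab}_{ij}$, where the upper pair of indices refers to the left action and the lower pair to the right action. For this base algebra, the two monoidal products of \cite{BGL} are
\[
(M\circ N)^{ab}_{cd}=\bigoplus_{i,j}M^{ab}_{ij}\ox N^{ij}_{cd},
\qquad
(M\bullet N)^{ab}_{ij}=\bigoplus_{l,n}M^{al}_{in}\ox N^{lb}_{nj}.
\]
The interchange law $(A\bullet B)\circ(C\bullet D)\to(A\circ C)\bullet(B\circ D)$ acts on the summand
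\[
A^{al}_{in}\ox B^{lb}_{nj}\ox C^{in'}_{cr}\ox D^{n'j}_{rd}
\]
by flipping the middle factors if $n=n'$, and by zero otherwise. By \cite{BGL}, the bimonoids in this duoidal category are the weak bialgebras \cite{BNS} with base $k^X$. They are also known as face algebras \cite{Hay}.

Explicitly, such a bimonoid is a vector space $W$ which is an algebra and a coalgebra, together with orthogonal idempotents $e_{ij}$, for $i,j\in X$, whose sum is $1$. We put $W^{ab}_{ij}=e_{ab}We_{ij}$, so that $W$ is a linear category with object set $X\times X$. A pair $(w,w')$ is \emph{composable} if $w\in We_{ij}$ and $w'\in e_{ij}W$ for some $i,j$. The axioms are
\begin{align}
\Delta(e_{ij})&=\textstyle\sum_l e_{il}\ox e_{lj},\quad \epsilon(e_{ij})=\delta_{ij},\label{eq:B1}\\
\Delta(ww')&=\Delta(w)\Delta(w')\quad\text{for all } w,w',\label{eq:B2}\\
\epsilon(ww')&=\epsilon(w)\epsilon(w')\quad\text{for composable } w,w'.\label{eq:B3}
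\end{align}
The first two imply
\begin{equation}\label{eq:legs}
\Delta(W^{ab}_{ij})\subseteq\bigoplus_{l,n}W^{al}_{in}\ox W^{lb}_{nj}.
\end{equation}
An \emph{antipode} is an anti-algebra map $S:W\to W$ such that $S(e_{ij})=e_{ji}$ and
\begin{equation}\label{eq:S}
w_1S(w_2)=\epsilon(w)\sum_l e_{al},\qquad
S(w_1)w_2=\epsilon(w)\sum_n e_{ni}
\qquad\text{for } w\in W^{ab}_{ij}.
\end{equation}
A bimonoid with an antipode will be called a \emph{weak Hopf algebra over $X$}. Only the displayed identities are used below, so the reader may take them as the definition.

\section{Gluing the objects of a bimonoid.}\label{sec:gluing}

Let a finite group $\Gamma$ act on $X$ from the right. In the Hopf algebra $k^\Gamma$ of functions on $\Gamma$, denote by $p_{ij}$ the characteristic function of $\{\gamma: i\gamma=j\}$. The matrix $(p_{ij})$ is multiplicative and $S(p_{ij})=p_{ji}$. Each of its rows, and each of its columns, consists of orthogonal idempotents with sum $1$.

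\begin{definition}\label{def:gluing}
For a weak Hopf algebra $W$ over $X$, let $W_\Gamma$ be the quotient of the free product of $k^\Gamma$ and the tensor algebra on the vector space $W$ by the relations
\[
\overline{e_{ij}}=p_{ij},\qquad
\overline w\,\overline{w'}=\overline{ww'}\quad\text{for composable } w,w'.
\]
Here $\overline w$ stands for the generator corresponding to $w\in W$.
\end{definition}

Thus an algebra map $W_\Gamma\to A$ is the same as an algebra map $\varphi:k^\Gamma\to A$ together with a linear map $F:W\to A$, such that $F(e_{ij})=\varphi(p_{ij})$ and $F$ is multiplicative on composable pairs. The map $w\mapsto\overline w$ is not multiplicative in general. The next lemma records the cases in which we need it to be.

\begin{lemma}\label{lem:apart}
Let $w\in We_{ij}$ and $w'\in e_{i'j'}W$. If $i=i'$ or $j=j'$, then $\overline w\,\overline{w'}=\overline{ww'}$.
\end{lemma}

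\begin{proof}
If $(i,j)=(i',j')$, this is a defining relation. Otherwise $ww'=0$. The defining relations give $\overline w=\overline w\,p_{ij}$ and $\overline{w'}=p_{i'j'}\overline{w'}$. Since $p_{ij}$ and $p_{i'j'}$ occupy different places in one row or in one column, also $\overline w\,\overline{w'}=0$.
\end{proof}

\begin{theorem}\label{thm:gluing}
The algebra $W_\Gamma$ is a Hopf algebra. The canonical map $k^\Gamma\to W_\Gamma$ is a Hopf algebra map, and
\begin{equation}\label{eq:glued}
\Delta(\overline w)=\overline{w_1}\ox\overline{w_2},\qquad
\epsilon(\overline w)=\epsilon(w),\qquad
S(\overline w)=\overline{S(w)}
\qquad\text{for } w\in W.
\end{equation}
\end{theorem}

\begin{proof}
For $w=e_{ij}$, the formulae in \eqref{eq:glued} agree with the structure maps of $k^\Gamma$ evaluated at $p_{ij}$. Take a composable pair $w\in We_{ij}$ and $w'\in e_{ij}W$. By \eqref{eq:legs},
\[
\Delta(w)\in\bigoplus_n We_{in}\ox We_{nj},\qquad
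\Delta(w')\in\bigoplus_{n'}e_{in'}W\ox e_{n'j}W.
\]
So Lemma \ref{lem:apart} applies in both tensor factors. Together with \eqref{eq:B2}, it gives
\[
\overline{w_1}\,\overline{w'_1}\ox\overline{w_2}\,\overline{w'_2}
=\overline{w_1w'_1}\ox\overline{w_2w'_2}
=\overline{(ww')_1}\ox\overline{(ww')_2}.
\]
Hence $\Delta$ extends to a unital algebra map $W_\Gamma\to W_\Gamma\ox W_\Gamma$. By \eqref{eq:B3}, $\epsilon$ extends to an algebra map $W_\Gamma\to k$. The pair $(S(w'),S(w))$ is composable, so $S$ extends to an anti-algebra map $W_\Gamma\to W_\Gamma$. Coassociativity and counitality hold on the generators, hence everywhere.

Since $S$ is an anti-algebra map, it suffices to check the antipode axioms on the generators as well. They hold on $k^\Gamma$. Let $w\in W^{ab}_{ij}$ and consider a term $v\ox v'\in W^{al}_{in}\ox W^{lb}_{nj}$ of $\Delta(w)$. Then $S(v')\in e_{jn}W$ and $S(v)\in We_{la}$, so Lemma \ref{lem:apart} applies to the pairs $(v,S(v'))$ and $(S(v),v')$. By \eqref{eq:S},
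\begin{align*}
\overline{w_1}\,S(\overline{w_2})&=\overline{w_1S(w_2)}=\epsilon(w)\textstyle\sum_l p_{al}=\epsilon(w)1,\\
S(\overline{w_1})\,\overline{w_2}&=\overline{S(w_1)w_2}=\epsilon(w)\textstyle\sum_n p_{ni}=\epsilon(w)1.\qedhere
\end{align*}
\end{proof}

\begin{example}
Let $W$ be the linear span of a groupoid with object set $X$. Here $e_{ii}$ is the identity morphism at $i$, and $e_{ij}=0$ for $i\neq j$. If $\Gamma$ is trivial, then $W_\Gamma$ is the group algebra of the universal group of the groupoid, in the sense of \cite{Hig}.
\end{example}

\section{Example: the Lee--Yang weak Hopf algebra.}\label{sec:LY}

From now on, except in Corollary \ref{cor:fields}, we fix $z\in k$ such that
\[
z^2+z=1.
\]
In particular, $z$ and $1+z$ are non-zero. Over $\mathbb C$, the weak Hopf algebra of this section is the one in \cite{BSz}, written in a basis which avoids square roots. We verify its axioms, since we need it over other fields too.

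\begin{para}\textbf{The algebra.}\label{par:algebra}
Put $X=\{0,1\}$. Let $W$ be generated by orthogonal idempotents $e_{00},e_{01},e_{10},e_{11}$ with sum $1$ and by the elements
\[
s\in W^{11}_{00},\quad s^*\in W^{00}_{11},\quad
t\in W^{11}_{01},\quad t^*\in W^{01}_{11},\quad
u\in W^{01}_{10},\quad u^*\in W^{10}_{01},
\]
subject to the relations
\begin{equation}\label{eq:relW}
\begin{gathered}
s^*s=e_{00},\qquad t^*t=e_{01},\qquad s^*t=0,\qquad t^*s=0,\\
ss^*+tt^*=e_{11},\qquad uu^*=e_{01},\qquad u^*u=e_{10}.
\end{gathered}
\end{equation}
The stars are only a part of the names. The entries of the arrays
\[
\begin{pmatrix}e_{00}&s^*\\ s&ss^*\end{pmatrix},
\qquad
\begin{pmatrix}e_{01}&t^*&u\\ t&tt^*&tu\\ u^*&u^*t^*&e_{10}\end{pmatrix}
\]
multiply as the matrix units of $M_2(k)\times M_3(k)$, and their span contains the generators. Conversely, these matrix units obey \eqref{eq:relW}. So $W\cong M_2(k)\times M_3(k)$.

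The element $m:=ss^*-z\,tt^*$ satisfies
\begin{equation}\label{eq:m}
ms=s,\quad s^*m=s^*,\quad mt=-zt,\quad t^*m=-zt^*,\quad m^2+z\,tt^*=e_{11}.
\end{equation}
\end{para}

\begin{para}\textbf{The coalgebra.}\label{par:coalgebra}
Consider the matrix
\begin{equation}\label{eq:x}
x=(x_{\alpha\beta})_{\alpha,\beta=1}^3=
\begin{pmatrix}
s^*&t^*&u\\
z\,u^*t^*&m&tu\\
z\,u^*&t&s
\end{pmatrix}.
\end{equation}
Since $1+z\neq0$, its nine entries and the four elements $e_{ij}$ form a basis of $W$. We make $W$ a coalgebra by declaring both $(e_{ij})$ and $x$ to be multiplicative.

Regard the indices $1,2,3$ as the edges $0\to1$, $1\to1$, $1\to0$, respectively, of a graph with vertex set $X$. Write $\partial_0\alpha$ for the source and $\partial_1\alpha$ for the target of an edge $\alpha$. By inspection,
\begin{equation}\label{eq:edges}
x_{\alpha\beta}\in e_{\partial_0\alpha,\partial_0\beta}\,W\,e_{\partial_1\alpha,\partial_1\beta}.
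\end{equation}
\end{para}

\begin{proposition}\label{prop:W}
With the structures in Paragraphs \ref{par:algebra} and \ref{par:coalgebra}, $W$ is a weak Hopf algebra over $X$. Its antipode is given by $S(e_{ij})=e_{ji}$ and
\begin{equation}\label{eq:antipode}
\begin{aligned}
S(s)&=s^*,& S(t)&=z\,u^*t^*,& S(u)&=z^{-1}u,\\
S(s^*)&=s,& S(t^*)&=z^{-1}tu,& S(u^*)&=z\,u^*.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Axiom \eqref{eq:B1} holds by definition. The counit takes the value $1$ on the four matrix units of $M_2(k)$ and it vanishes on $M_3(k)$. This gives \eqref{eq:B3}.

We turn to \eqref{eq:B2}. The first and the last rows of $x$ yield
\begin{equation}\label{eq:first}
\begin{aligned}
\Delta(s^*)&=s^*\ox s^*+t^*\ox z\,u^*t^*+u\ox z\,u^*,\\
\Delta(t^*)&=s^*\ox t^*+t^*\ox m+u\ox t,\\
\Delta(u)&=s^*\ox u+t^*\ox tu+u\ox s,
\end{aligned}
\end{equation}
\begin{equation}\label{eq:last}
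\begin{aligned}
\Delta(s)&=s\ox s+t\ox tu+u^*\ox z\,u,\\
\Delta(t)&=s\ox t+t\ox m+u^*\ox z\,t^*,\\
\Delta(u^*)&=s\ox u^*+t\ox u^*t^*+u^*\ox s^*.
\end{aligned}
\end{equation}
The elements $\Delta(e_{ij})$ are orthogonal idempotents. By \eqref{eq:edges}, each generator $w\in W^{ab}_{ij}$ satisfies $\Delta(w)=\Delta(e_{ab})\Delta(w)\Delta(e_{ij})$. Let us check that the relations \eqref{eq:relW} are preserved.

An element in \eqref{eq:first} is multiplied by an element in \eqref{eq:last} according to the rule
\[
(s^*\ox A+t^*\ox B+u\ox C)(s\ox A'+t\ox B'+u^*\ox C')
=e_{00}\ox AA'+e_{01}\ox(BB'+CC').
\]
Using \eqref{eq:m}, we obtain
\begin{align*}
\Delta(s^*)\Delta(s)&=e_{00}\ox e_{00}+e_{01}\ox(z+z^2)e_{10}=\Delta(e_{00}),\\
\Delta(t^*)\Delta(t)&=e_{00}\ox e_{01}+e_{01}\ox(m^2+z\,tt^*)=\Delta(e_{01}),\\
\Delta(s^*)\Delta(t)&=e_{01}\ox(z\,u^*t^*m+z^2u^*t^*)=0,\\
\Delta(t^*)\Delta(s)&=e_{01}\ox(mtu+z\,tu)=0,\\
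\Delta(u)\Delta(u^*)&=e_{00}\ox e_{01}+e_{01}\ox(tt^*+ss^*)=\Delta(e_{01}).
\end{align*}
In the opposite order, the product is
\[
ss^*\ox A'A+tt^*\ox B'B+tu\ox B'C+u^*t^*\ox C'B+e_{10}\ox C'C.
\]
The following table lists the second tensor factors in five such products. The columns are labelled by the first tensor factors.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|ccccc}
&ss^*&tt^*&tu&u^*t^*&e_{10}\\ \hline
\Delta(s)\Delta(s^*)&ss^*&z\,tt^*&z\,t&z^2t^*&z^2e_{01}\\
\Delta(t)\Delta(t^*)&tt^*&m^2&-z\,t&-z^2t^*&z\,e_{01}\\
\Delta(u^*)\Delta(u)&e_{10}&e_{10}&0&0&e_{00}\\
\Delta(t)\Delta(u)&tu&-z\,tu&s&z\,u&0\\
\Delta(u^*)\Delta(t^*)&u^*t^*&-z\,u^*t^*&u^*&s^*&0
\end{array}
\]
The sum of the first two rows is $e_{11}\ox e_{11}+e_{10}\ox e_{01}=\Delta(e_{11})$. The third row is $e_{11}\ox e_{10}+e_{10}\ox e_{00}=\Delta(e_{10})$. Thus all relations are preserved, and there is a multiplicative linear map $D:W\to W\ox W$ which agrees with $\Delta$ on the generators.

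The basis elements not yet covered are those in the middle row of $x$. Since $tt^*-m^2=-m$, the table gives
\begin{align*}
D(z\,u^*t^*)&=z\,u^*t^*\ox s^*+m\ox z\,u^*t^*+tu\ox z\,u^*,\\
D(m)&=z\,u^*t^*\ox t^*+m\ox m+tu\ox t,\\
D(tu)&=z\,u^*t^*\ox u+m\ox tu+tu\ox s.
\end{align*}
These are $\Delta(x_{21})$, $\Delta(x_{22})$ and $\Delta(x_{23})$. Hence $D=\Delta$, proving \eqref{eq:B2}.

The values in \eqref{eq:antipode} satisfy the defining relations of $W$ in the opposite algebra, with $e_{01}$ and $e_{10}$ interchanged. So they define an anti-algebra map $S$. It obeys \eqref{eq:S} for $w=e_{ij}$ by orthogonality of these idempotents. Applying $S$ to the entries of $x$, we get
\begin{equation}\label{eq:y}
y=\begin{pmatrix}
s&z^{-1}tu&z^{-1}u\\
z\,t&m&t^*\\
z^2u^*&z\,u^*t^*&s^*
\end{pmatrix}.
\end{equation}
For the entries of $x$, the conditions in \eqref{eq:S} read
\begin{align*}
xy&=\diag(e_{00}+e_{01},\ e_{10}+e_{11},\ e_{10}+e_{11}),\\
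yx&=\diag(e_{01}+e_{11},\ e_{01}+e_{11},\ e_{00}+e_{10}).
\end{align*}
By \eqref{eq:edges}, $(xy)_{\alpha\beta}=0$ unless $\partial_1\alpha=\partial_1\beta$, and $(yx)_{\alpha\beta}=0$ unless $\partial_0\alpha=\partial_0\beta$. The remaining entries are
\begin{align*}
(xy)_{11}&=e_{00}+(z+z^2)e_{01},&(yx)_{11}&=ss^*+tt^*+e_{01},\\
(xy)_{22}&=e_{10}+m^2+z\,tt^*,&(yx)_{22}&=z\,tt^*+m^2+e_{01},\\
(xy)_{33}&=e_{10}+tt^*+ss^*,&(yx)_{33}&=(z^2+z)e_{10}+e_{00},\\
(xy)_{12}&=t^*m+z\,t^*,&(yx)_{23}&=z\,tu+mtu,\\
(xy)_{21}&=z\,mt+z^2t,&(yx)_{32}&=z^2u^*t^*+z\,u^*t^*m.
\end{align*}
They have the required values by \eqref{eq:m}.
\end{proof}

\section{The glued algebra.}\label{sec:algebra}

Let $\Gamma=\mathbb Z/2$ act on $X=\{0,1\}$ by translation, and put $H:=W_\Gamma$ for the weak Hopf algebra $W$ in Section \ref{sec:LY}. We write $p=p_{00}=p_{11}$ and $q=p_{01}=p_{10}$, and we omit the bars.

\begin{proposition}\label{prop:H}
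The Hopf algebra $H$ is presented by idempotents $p$ and $q=1-p$, and generators
\[
s,s^*\in pHp,\qquad t\in pHq,\qquad t^*\in qHp,\qquad u,u^*\in qHq,
\]
with the relations
\begin{equation}\label{eq:relH}
s^*s=p=ss^*+tt^*,\qquad s^*t=0=t^*s,\qquad t^*t=uu^*=u^*u=q.
\end{equation}
The matrices $\left(\begin{smallmatrix}p&q\\q&p\end{smallmatrix}\right)$ and \eqref{eq:x} are multiplicative. The antipode fixes $p$ and $q$, it is given by \eqref{eq:antipode}, and it is bijective.
\end{proposition}

\begin{proof}
An algebra map $k^\Gamma\to A$ amounts to an idempotent $p\in A$. Given $p$, a map $F$ as after Definition \ref{def:gluing} is a linear functor from the category $W$ to the category with two objects $p,q$ and hom spaces $pAp$, $pAq$, $qAp$, $qAq$. Its object map is prescribed. Paragraph \ref{par:algebra} presents the category $W$ by six arrows and the relations \eqref{eq:relW}. So $F$ amounts to six elements of the appropriate hom spaces which obey \eqref{eq:relH}. This proves the first claim.

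The Hopf algebra structure is provided by Theorem \ref{thm:gluing} and Proposition \ref{prop:W}. The map $S^2$ fixes $p,s,s^*$, and it multiplies $t,t^*,u,u^*$ by $z,z^{-1},z^{-2},z^2$, respectively. This rescaling is an automorphism, so $S$ is bijective.
\end{proof}

Put $u^0=q$ and $u^{-r}=(u^*)^r$ for $r>0$. Furthermore, put
\[
f_0=f_0^*=q,\qquad f_a=s^{a-1}t,\qquad f_a^*=t^*(s^*)^{a-1}\qquad\text{for } a\geq1,
\]
with the convention $s^0=(s^*)^0=p$.

\begin{lemma}\label{lem:basis}
The elements $f_au^rf_b^*$, for $a,b\geq0$ and $r\in\mathbb Z$, form a basis of an ideal $I$ of $H$. Together with $p$, $s^a$ and $(s^*)^a$, for $a\geq1$, they form a basis of $H$. Moreover, $H/I\cong k[s^{\pm1}]$.
\end{lemma}

\begin{proof}
Let $I$ be the span of the elements $f_au^rf_b^*$. By \eqref{eq:relH}, multiplying $f_a$ on the left by a generator gives either zero or an element $f_{a'}u^r$. The symmetric statement holds for $f_b^*$. So $I$ is an ideal. It contains $q,t,t^*,u,u^*$, hence $H/I$ is generated by the mutually inverse elements $s$ and $s^*$. Therefore the listed elements span $H$.

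Let $N$ be the free $k[\lambda^{\pm1}]$-module with basis $v_0,v_1,v_2,\dots$. Define endomorphisms of $N$ by
\[
\begin{gathered}
qv_0=v_0,\qquad uv_0=\lambda v_0,\qquad u^*v_0=\lambda^{-1}v_0,\qquad tv_0=v_1,\qquad t^*v_1=v_0,\\
pv_a=v_a,\qquad sv_a=v_{a+1},\qquad s^*v_{a+1}=v_a\qquad\text{for } a\geq1,
\end{gathered}
\]
all other values on basis vectors being zero. They satisfy the defining relations of $H$. The element $f_au^rf_b^*$ acts as $\lambda^r$ times the matrix unit $E_{ab}$. The matrices of $p$, $s^a$ and $(s^*)^a$ are supported on pairwise different diagonals, and each has infinitely many non-zero entries. So the listed elements act by linearly independent operators. The last claim follows from the first two.
\end{proof}

\begin{proposition}\label{prop:notnoeth}
The algebra $H$ is prime. It contains an infinite set of non-zero orthogonal idempotents, hence it is neither left nor right noetherian.
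\end{proposition}

\begin{proof}
By the proof of Lemma \ref{lem:basis}, $H$ acts faithfully on $N$. The elements $f_af_a^*$ act as $E_{aa}$, so they are non-zero orthogonal idempotents. The left ideals, and also the right ideals, generated by the first $n$ of them form a strictly increasing chain.

If $h\in H$ is non-zero, then so is some matrix entry $f_a^*hf_b$. Thus every non-zero ideal meets $qHq\cong k[\lambda^{\pm1}]$ non-trivially. Since this corner is a domain, $H$ is prime.
\end{proof}

\section{The coalgebra structure and the growth.}\label{sec:growth}

Let $V\subseteq H$ be the image of $W$. It is spanned by $p$, $q$ and the entries of $x$. So it contains $1$ and it generates $H$.

For words $\alpha=\alpha_1\cdots\alpha_n$ and $\beta=\beta_1\cdots\beta_n$ in the edges $1,2,3$, put
\[
x_{\alpha\beta}=x_{\alpha_1\beta_1}\cdots x_{\alpha_n\beta_n}\in H.
\]
Call $\alpha$ \emph{reduced} if no two consecutive edges form a path; that is, if $\partial_1\alpha_r\neq\partial_0\alpha_{r+1}$ for all $r$. For $n\geq1$, let $x^{(n)}$ be the matrix $(x_{\alpha\beta})$ indexed by the reduced words of length $n$, and let $C_n$ be the span of its entries. Put $C_0=kp+kq$.

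\begin{lemma}\label{lem:span}
For all $n\geq1$, the matrix $x^{(n)}$ is multiplicative of size $n+2$, and $V^n=C_0+C_1+\dots+C_n$.
\end{lemma}

\begin{proof}
The idempotent $p_{ij}$ depends only on $i+j\in\mathbb Z/2$, and $pq=qp=0$. So by \eqref{eq:edges}, $x_{\alpha\beta}=0$ unless
\begin{equation}\label{eq:gap}
\partial_1\alpha_r+\partial_0\alpha_{r+1}=\partial_1\beta_r+\partial_0\beta_{r+1}
\quad\text{in }\mathbb Z/2,\quad\text{for all } r.
\end{equation}
In particular, $x_{\alpha\beta}=0$ if exactly one of the two words is reduced. The matrix indexed by all words of length $n$ is multiplicative, because $\Delta$ and $\epsilon$ are algebra maps. We have just seen that it is block diagonal with $x^{(n)}$ as a block. Hence $x^{(n)}$ is multiplicative.

Assume that \eqref{eq:gap} holds and $\alpha$ is not reduced. Then both sides of \eqref{eq:gap} vanish for some $r$. The factors of $x_{\alpha\beta}$ at positions $r$ and $r+1$ then come from a composable pair in $W$. So their product lies in $V$, and $x_{\alpha\beta}\in V^{n-1}$. Since also $C_0V=VC_0=V$, we get $V^n=V^{n-1}+C_n$ for $n\geq2$. Clearly $V=C_0+C_1$.

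In a reduced word, the letters $1$ and $2$ can be followed only by $1$, and the letter $3$ only by $2$ or $3$. So the reduced words of length $n$ are
\[
\omega_0=1^n,\qquad \omega_i=3^{i-1}\,2\,1^{n-i}\quad(1\leq i\leq n),\qquad \omega_{n+1}=3^n,
\]
where exponents denote repetition.
\end{proof}

\begin{lemma}\label{lem:independent}
The elements $p$, $q$ and the entries of all the matrices $x^{(n)}$, for $n\geq1$, are linearly independent.
\end{lemma}

\begin{proof}
The $r$th letter of $\omega_i$ is $3$, $2$ or $1$, according as $r<i$, $r=i$ or $r>i$. Writing $x^{(n)}_{ij}=x_{\omega_i\omega_j}$, we read off from \eqref{eq:x} that
\[
x^{(n)}_{ij}=
\begin{cases}
f_i\,u^{j-i}\,f^*_{n+1-j}&\text{if } 1\leq i<j,\\
f_0\,u^{j-1}\,f^*_{n+1-j}&\text{if } 0=i<j,\\
z^{i-j}f_j\,u^{j-i}\,f^*_{n+1-i}&\text{if } j<i\leq n,\\
z^{n-j}f_j\,u^{j-n}\,f^*_0&\text{if } j<i=n+1.
\end{cases}
\]
Thus every off-diagonal entry is a non-zero multiple of a basis element $f_au^rf_b^*$. In each of the four cases, $(a,r,b)$ determines $(n,i,j)$. The triples which occur satisfy, respectively,
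\[
a\geq1,\ r\geq1;\qquad a=0,\ r\geq0;\qquad b\geq1,\ r\leq-1;\qquad b=0,\ r\leq0.
\]
The only triple satisfying two of these conditions is $(0,0,0)$, and it does not occur since $n\geq1$. Hence $q=f_0f_0^*$ and the off-diagonal entries are multiples of pairwise different basis elements. None of these basis elements is among
\begin{equation}\label{eq:toeplitz}
p,\quad s^a,\quad (s^*)^a,\quad f_af_b^*\qquad(a,b\geq1).
\end{equation}

Let $T$ be the span of the elements \eqref{eq:toeplitz}. It remains to see that $p$ and the diagonal entries form a basis of $T$. The diagonal entries of $x^{(n)}$ are $s^n$, $(s^*)^n$, and the elements $s^am(s^*)^b$ with $a,b\geq0$ and $a+b=n-1$. By \eqref{eq:relH},
\begin{align*}
f_{a+1}f^*_{b+1}&=s^a(s^*)^b-s^{a+1}(s^*)^{b+1},\\
s^am(s^*)^b&=(1+z)\,s^{a+1}(s^*)^{b+1}-z\,s^a(s^*)^b.
\end{align*}
Both formulae are triangular with respect to $\min(a,b)$, with non-zero leading coefficients. By the first one, the elements $s^a(s^*)^b$, for $a,b\geq0$, form a basis of $T$. By the second one, so do $p$ and the diagonal entries.
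\end{proof}

\begin{theorem}\label{thm:main}
Let $k$ be a field containing a root of $z^2+z=1$. Then $H$ is a finitely presented prime Hopf algebra over $k$ with bijective antipode, and it has the following properties.
\begin{itemize}
\item[(i)] $\GK H=3$. More precisely, $\dim V^n=2+3^2+4^2+\dots+(n+2)^2$ for all $n\geq1$.
\item[(ii)] $H$ is neither left nor right noetherian.
\item[(iii)] As a coalgebra, $H\cong k^{\mathbb Z/2}\oplus\bigoplus_{d\geq3}M_d(k)^*$. In particular, $H$ is cosemisimple if the characteristic of $k$ is not $2$.
\end{itemize}
\end{theorem}

\begin{proof}
Propositions \ref{prop:H} and \ref{prop:notnoeth} give everything except (i) and (iii). By Lemmas \ref{lem:span} and \ref{lem:independent}, $V^n=C_0\oplus\dots\oplus C_n$. Here $C_0\cong k^{\mathbb Z/2}$, and $C_j\cong M_{j+2}(k)^*$ for $j\geq1$, as coalgebras. This proves (i) and the decomposition in (iii). If $2\neq0$ in $k$, then $C_0$ is spanned by the group-like elements $1$ and $p-q$.
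\end{proof}

\begin{corollary}\label{cor:fields}
Let $k$ be any field and let $d\geq6$ be an integer. There is an affine Hopf algebra over $k$ of GK dimension $d$ which is neither left nor right noetherian, and which is cosemisimple if the characteristic is not $2$. If $k$ contains a root of $z^2+z=1$, in particular if $k$ is algebraically closed, then the same holds for all $d\geq3$.
\end{corollary}

\begin{proof}
Tensoring with the group algebra of $\mathbb Z$ raises the GK dimension by one and preserves the other listed properties. So by Theorem \ref{thm:main}, we only need an example with $d=6$ when $z^2+z-1$ is irreducible over $k$.

In this case the characteristic is not $5$, so the polynomial is separable. Its roots $z,z'$ generate a quadratic Galois extension $K$ of $k$. Let $H_z$ and $H_{z'}$ be the corresponding Hopf algebras over $K$. The relations \eqref{eq:relH} do not involve $z$. Hence the non-trivial automorphism of $K$ over $k$ extends to mutually inverse semilinear maps between $H_z$ and $H_{z'}$ which fix the generators. Both are denoted by $\sigma$. They preserve the Hopf algebra structures, and so does the semilinear involution
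\[
h\ox h'\mapsto\sigma(h')\ox\sigma(h)
\]
of $H_z\ox_KH_{z'}$. By Galois descent, its fixed points form a Hopf algebra $H'$ over $k$ such that $K\ox H'\cong H_z\ox_KH_{z'}$.

Since $(V\ox V)^n=V^n\ox V^n$, the right hand side is affine of GK dimension $6$. Hence so is $H'$. Cosemisimplicity descends along field extensions as well. If $H'$ were left or right noetherian, then so would be its finite extension $K\ox H'$, and also the quotient $H_z$ of the latter. This contradicts Theorem \ref{thm:main}.
\end{proof}

\section{Homological properties and the compact form.}\label{sec:further}

The aim of this section is to show that neither finite global dimension nor a compact real structure restores a positive answer.

Recall that for a Hopf algebra $A$ to be Artin--Schelter Gorenstein, it is necessary that $\bigoplus_i\Ext^i_A(k,A)$ be one dimensional. By \cite{LL}, the left global dimension of a Hopf algebra is equal to the projective dimension of its trivial left module $k$.

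\begin{proposition}\label{prop:homological}
The Hopf algebra $H$ has global dimension one on both sides, and $\Ext^1_H(k,H)$ is infinite dimensional. In particular, $H$ is not Artin--Schelter Gorenstein.
\end{proposition}

\begin{proof}
We have $f_1^*s=0$ and $f_{b+1}^*s=f_b^*$ for $b\geq1$. So right multiplication by $s$ is locally nilpotent on $Ip$, and right multiplication by $p-s$ is bijective on $Ip$. On $Hp/Ip\cong k[s^{\pm1}]$, the latter map is injective with cokernel $k$. Thus we have a projective resolution
\[
0\longrightarrow Hp\xrightarrow{\ (-)(p-s)\ }Hp\xrightarrow{\ \epsilon\ }k\longrightarrow0.
\]
Hence $\Ext^1_H(k,H)\cong pH/(p-s)H$. Left multiplication by $p-s$ is injective on $pH/pI$, so $pI/(p-s)I$ embeds in this space. Now $pI=\bigoplus_{a\geq1}f_aH$, each summand is isomorphic to $qH$, and $s$ maps each summand isomorphically onto the next one. Therefore $pI/(p-s)I\cong qH$, which is infinite dimensional.

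In particular, $k$ has projective dimension exactly one. Since the antipode is bijective, the left and right global dimensions agree.
\end{proof}

Brown and Goodearl \cite{BGo} asked whether all noetherian Hopf algebras are Artin--Schelter Gorenstein. By Proposition \ref{prop:homological}, the noetherian hypothesis in their question cannot be replaced by `affine of finite GK dimension'.

Following \cite{DK}, the \emph{algebra of a compact matrix quantum group} is a complex Hopf $*$-algebra generated by the entries of a unitary multiplicative matrix. We denote the involution by $\dagger$.

\begin{proposition}\label{prop:compact}
Let $k=\mathbb C$ and $z=(\sqrt5-1)/2$. Then $H$ is the algebra of a compact matrix quantum group, with the involution determined by
\[
p^\dagger=p,\qquad s^\dagger=s^*,\qquad t^\dagger=t^*,\qquad u^\dagger=z\,u^*.
\]
\end{proposition}

\begin{proof}
The relations \eqref{eq:relH} are preserved, so these formulae define a conjugate linear anti-multiplicative involution of $H$. Put $(\rho_1,\rho_2,\rho_3)=(z,1,1)$. A comparison of \eqref{eq:x} and \eqref{eq:y} shows that
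\[
x_{\alpha\beta}^\dagger=\rho_\alpha^{-1}\rho_\beta\,S(x_{\beta\alpha})
\qquad\text{for }\alpha,\beta\in\{1,2,3\}.
\]
Since $S$ is an anti-coalgebra map, the matrix $(x_{\alpha\beta}^\dagger)$ is multiplicative. Hence $\Delta$ commutes with the involution on the generators, and $H$ is a Hopf $*$-algebra.

The multiplicative matrix with entries $v_{\alpha\beta}=(\rho_\alpha/\rho_\beta)^{1/2}x_{\alpha\beta}$ satisfies $v_{\alpha\beta}^\dagger=S(v_{\beta\alpha})$, so it is unitary. The group-like element $p-q$ is unitary too. The entries of the block sum of $v$ and $(p-q)$ generate $H$.
\end{proof}

\begin{remark}
For this involution, $s$, $t$ and $z^{-1/2}u$ are partial isometries. In terms of them, \eqref{eq:relH} becomes the set of Cuntz--Krieger relations of the graph with two vertices, a loop at each, and one edge joining them. By \cite{HS}, the $C^*$-algebra of this graph is isomorphic to $C(SU_\nu(2))$, for any $0<\nu<1$. So this $C^*$-algebra is the universal completion of $H$. The quantum group in Proposition \ref{prop:compact} is nevertheless different from $SU_\nu(2)$: by Theorem \ref{thm:main}(iii), it has no irreducible representation of dimension two.
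\end{remark}

\begin{remark}
The algebra $H$ is not even directly finite, since $(s^*+q)(s+q)=1$ and $(s+q)(s^*+q)=1-tt^*$. Our construction therefore says nothing about the question in the Introduction when it is restricted to domains. Nor does it decide whether there is a counterexample of GK dimension less than three.
\end{remark}

\end{document}
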